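# Coarse embeddability of Banach spaces does not imply uniform embeddability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that coarse and uniform embeddability between Banach spaces are not equivalent. There is a separable Banach space that contains a coarse Lipschitz copy of every separable metric space, but no uniform copy of the unit ball of $c_0$. There is also a separable reflexive space into which Hilbert space embeds coarse Lipschitzly but not uniformly. The same holds with $\ell_p$ or $L_p$, $1\le p<\infty$, in place of Hilbert space.

## 1. Introduction

All Banach spaces are real, and $B_X$ is the closed unit ball of $X$. For a map $f$ between metric spaces, put
$$\omega_f(t)=\sup_{d(x,y)\le t}d(f(x),f(y)),\qquad \rho_f(t)=\inf_{d(x,y)\ge t}d(f(x),f(y)).$$
The map $f$ is

- a *uniform embedding* if $\omega_f(t)\to0$ as $t\to0$ and $\rho_f(t)>0$ for all $t>0$;
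- a *coarse embedding* if $\omega_f(t)<\infty$ for all $t$ and $\rho_f(t)\to\infty$ as $t\to\infty$;
- a *coarse Lipschitz embedding* if $C^{-1}d(x,y)-C\le d(f(x),f(y))\le Cd(x,y)+C$ for some $C$ and all $x,y$.

**Problem** ([Br, Problem 1.1], [R2, Problem 12]). Let $X$ and $Y$ be Banach spaces. Does $X$ embed coarsely into $Y$ if and only if it embeds uniformly into $Y$?

### Previous results

The answer is positive when $Y$ is a Hilbert space (Randrianarivony [Ra], building on [AMM]), when $Y=\ell_\infty$ (Kalton [K3]), and when $Y=c_0(\Gamma)$ (Swift [Sw]). Extending results of [R1] and [Br], Rosendal [R2] proved that uniform embeddability implies coarse embeddability whenever $Y\oplus Y$ embeds isomorphically into $Y$.

In the negative direction, Kalton [K4] constructed separable spaces that are coarsely equivalent but not uniformly homeomorphic. Naor [N] constructed a Lipschitz map on a net of a Banach space that is at infinite distance from every uniformly continuous map. These statements do not exclude arbitrary uniform embeddings. The concentration inequalities of Kalton [K2] and of Baudier, Lancien and Schlumprecht [BLS] do exclude them for certain targets, but they exclude coarse embeddings at the same time. In 2026, Das [D] recorded that neither implication in the Problem was known.

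### New results

We answer the Problem in the negative.

**Theorem A.** *For every Banach space $X$ there is a Banach space $Z_X$, separable if $X$ is, such that:*

1. *there is a bijective coarse Lipschitz embedding of $X\oplus K$ onto $Z_X$, for some closed subspace $K\subset Z_X$;*
2. *$B_{c_0}$ does not embed uniformly into $Z_X$.*

Thus $c_0$ embeds coarsely, but not uniformly, into $Z_{c_0}$. By Aharoni's theorem [A], $Z_{c_0}$ contains a coarse Lipschitz copy of every separable metric space. Moreover, $c_0\oplus K$ and $Z_{c_0}$ are coarsely equivalent, yet the first does not even embed uniformly into the second. This strengthens the theorem of [K4] quoted above.

The implication also fails when the domain is Hilbert space and the target is reflexive.

**Theorem B.** *Let $X$ be a subspace of $L_1[0,1]$, or a quotient of a subspace of a Banach space that has nontrivial type and an unconditional finite-dimensional decomposition. There is a separable reflexive space $R$ such that:*

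1. *$X$ admits a coarse Lipschitz embedding into $R$;*
2. *no infinite-dimensional Banach space of finite cotype has a unit ball that embeds uniformly into $R$;*
3. *$R\oplus R$ embeds isomorphically into $R$.*

Every such $X$ has finite cotype. The class includes $\ell_p$ and $L_p[0,1]$ for $1\le p<\infty$. Every infinite-dimensional $C(K)$ space contains $c_0$, so the two theorems give the following.

**Corollary.** *Let $X$ be $c_0$, an infinite-dimensional $C(K)$ space, $\ell_p$ or $L_p[0,1]$, where $1\le p\le\infty$. There is a Banach space into which $X$ embeds coarsely but not uniformly.*

In Section 6 we show that "reflexive" cannot be replaced by "superreflexive" in Theorem B. We do not decide whether uniform embeddability implies coarse embeddability for targets that do not contain their square.

### The method

We follow the scheme of Braga and Oikhberg [BO, Section 3], who separate two notions of embeddability for operator spaces. They use Kalton's construction [K4]: take an operator $Q$, renorm its domain by $\max\{2^{-n}\|y\|,\|Qy\|\}$, and sum the resulting spaces. The renormings provide an embedding of the weaker kind. To exclude the stronger kind, they use strict singularity on each finite set of coordinates, where the renormings make no difference. A gliding hump argument handles the remaining coordinates.

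We apply this scheme to uniformly continuous maps. Concentration inequalities replace strict singularity. Their constants blow up with the number of coordinates, so the cutoff between head and tail must be fixed *before* the scale is chosen. We achieve this by applying concentration to the sequence of coordinate norms, simultaneously for a family of arbitrarily fine configurations.

Theorem B also needs a replacement for the quotient map $Q$. We build it from Lozanovskii's factorization, whose use with Tsirelson-type spaces goes back to Odell and Schlumprecht [OS].

## 2. Preliminaries

**Sums.** Let $E$ have a normalized $1$-unconditional basis $(e_n)$. The space $(\sum Y_n)_E$ consists of the sequences $y=(y_n)$, $y_n\in Y_n$, for which
$$|y|:=\sum_n\|y_n\|e_n$$
converges in $E$. Its norm is $\|y\|=\|\,|y|\,\|_E$. It is reflexive if $E$ and all $Y_n$ are.

We write $P_N$ for the projection onto the first $N$ coordinates, both in $E$ and in the sum. The map $y\mapsto|y|$ is $1$-Lipschitz, and
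$$\|(I-P_N)y\|=\|(I-P_N)|y|\,\|.\tag{1}$$

**Ultrafilters.** "For $\mathcal V$-most $s$" means "for all $s$ in some member of the ultrafilter $\mathcal V$". The product $\mathcal V_1\otimes\dots\otimes\mathcal V_k$ is the ultrafilter corresponding to the iterated limit $\lim_{s_1,\mathcal V_1}\cdots\lim_{s_k,\mathcal V_k}$. This product is associative.

A bounded map into a reflexive space has a weak limit along every ultrafilter. Along a product, this limit can be computed one variable at a time. Uniformly continuous maps on balls are bounded.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and put $\mathcal U_k=\mathcal U^{\otimes k}$. For each $N$, we have $N<n_1<\dots<n_k$ for $\mathcal U_k$-most $\mathbf n\in\mathbb N^k$. Consequently,
$$\text{every }A\in\mathcal U_k\text{ contains increasing tuples }\mathbf n,\mathbf n'\text{ with }n_k<n_1'.\tag{2}$$

**Gluing.** We use the following form of the standard barycentric gluing argument.

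**Lemma 1.** *Suppose that $h_n:2^{n+1}B_X\to Y_n$, $n\ge1$, satisfy $h_n(0)=0$ and*
$$\big|\,\|h_n(x)-h_n(y)\|-\|x-y\|\,\big|\le4.\tag{3}$$
*There are functions $\lambda_n:[0,\infty)\to[0,1]$, with $\sum_n\lambda_n=1$ and $\lambda_n=0$ on $[2^{n+1},\infty)$, such that $\sigma(x)=(\lambda_n(\|x\|)h_n(x))_n$ defines a map $X\to(\sum Y_n)_E$ with*
$$\tfrac12\|x-y\|-2-8\,\big|\|x\|-\|y\|\big|\ \le\ \|\sigma(x)-\sigma(y)\|\ \le\ 33\|x-y\|+4.$$
*In particular, $x\mapsto(8\|x\|,\sigma(x))$ is a coarse Lipschitz embedding of $X$ into $\mathbb R\oplus_1(\sum Y_n)_E$.*

*Proof.* Extend $h_n$ by zero to $X$. Then $\|h_n(x)\|\le2^{n+2}$ for all $x$.

Let $\lambda_n(2^n)=1$, and $\lambda_n(2^j)=0$ for $j\ge1$, $j\neq n$. Make $\lambda_n$ affine on each $[2^j,2^{j+1}]$, $j\ge1$, and constant on $[0,2]$. At each point at most two of these functions are nonzero, and $\lambda_n$ is $2^{1-n}$-Lipschitz.

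Let $a=\|x\|\le b=\|y\|$. The $n$th coordinate of $\sigma(x)-\sigma(y)$ is
$$\lambda_n(b)\big(h_n(x)-h_n(y)\big)+\big(\lambda_n(a)-\lambda_n(b)\big)h_n(x).$$
The second term has norm at most $8(b-a)$, and it is nonzero for at most four values of $n$. If $\lambda_n(b)\ne0$, then (3) applies to $x$ and $y$. Summing over $n$ gives the upper bound. A coordinate with $\lambda_n(b)\ge\frac12$ gives the lower bound. ∎

## 3. Proof of Theorem A

**Proposition 2.** *Let $Z=(\sum Y_n)_{\ell_1}$, where each $Y_n$ is reflexive or isomorphic to some $\ell_1(\Gamma)$. Then $\rho_f(1)=0$ for every uniformly continuous $f:B_{c_0}\to Z$.*

No bound on the isomorphism constants is assumed.

*Proof.* Define $x_k:\mathbb N^k\to B_{c_0}$ by
$$x_k(\mathbf n)(t)=\frac1k\,\#\{i:n_i\ge t\},\qquad t\in\mathbb N.$$
For increasing tuples we have the following.

- **(a)** If $n_k<m_1$, then $\|x_k(\mathbf n)-x_k(\mathbf m)\|=1$.
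- **(b)** If $n_1<m_1<\dots<n_k<m_k$, then $\|x_k(\mathbf n)-x_k(\mathbf m)\|\le1/k$.
- **(c)** $\|x_{kl}(n_1,\dots,n_{kl})-x_k(n_l,n_{2l},\dots,n_{kl})\|\le1/k$.

The first two are immediate. For (c), if a coordinate of the first vector equals $a/(kl)$, then the same coordinate of the second equals $\lceil a/l\rceil/k$.

Define an ultrafilter $\mathcal W$ on $B_{c_0}$ by
$$A\in\mathcal W\iff\{k:x_k^{-1}(A)\in\mathcal U_k\}\in\mathcal U.$$
By (2) and (a), every member of $\mathcal W$ contains two points at distance $1$.

Call a Banach space $Y$ *good* if every uniformly continuous map $B_{c_0}\to Y$ converges in norm along $\mathcal W$. This property is invariant under isomorphism. It suffices to prove that $Z$ is good.

*Step 1: reflexive spaces are good.* Let $Y$ be reflexive and let $f:B_{c_0}\to Y$ be uniformly continuous. Let $u_k$ be the weak limit of $f\circ x_k$ along $\mathcal U_k$. We first use Kalton's interlacing argument [K2] to show that
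$$\lim_{\mathcal U_k}\|f\circ x_k-u_k\|\le\omega_f(1/k).\tag{4}$$
Put $F=f\circ x_k-u_k$, and choose $\phi(\mathbf n)\in B_{Y^*}$ with $\langle\phi(\mathbf n),F(\mathbf n)\rangle=\|F(\mathbf n)\|$. Write $\operatorname{Lim}$ for the iterated limit $\lim_{n_1}\lim_{m_1}\cdots\lim_{n_k}\lim_{m_k}$ along $\mathcal U$.

In $\langle\phi(\mathbf n),F(\mathbf m)\rangle$, each variable occurs on only one side of the pairing. Taking the limits one at a time therefore gives
$$\operatorname{Lim}\langle\phi(\mathbf n),F(\mathbf m)\rangle=\big\langle w\text{-}\lim_{\mathcal U_k}\phi,\ w\text{-}\lim_{\mathcal U_k}F\big\rangle=0.$$
Hence, by (b),
$$\lim_{\mathcal U_k}\|F\|=\operatorname{Lim}\langle\phi(\mathbf n),F(\mathbf n)-F(\mathbf m)\rangle\le\omega_f(1/k).$$
This is (4).

Next, $u_{kl}-u_k$ is the weak limit along $\mathcal U_{kl}$ of
$$f(x_{kl}(n_1,\dots,n_{kl}))-f(x_k(n_l,n_{2l},\dots,n_{kl})).$$
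By (c), $\|u_{kl}-u_k\|\le\omega_f(1/k)$. The same holds with $k$ and $l$ exchanged, so
$$\|u_k-u_l\|\le\omega_f(1/k)+\omega_f(1/l).$$
Thus $(u_k)$ converges in norm to some $u$. By (4),
$$\lim_{\mathcal W}\|f-u\|\le\lim_{k,\mathcal U}\big(\omega_f(1/k)+\|u_k-u\|\big)=0.$$

*Step 2: $\ell_1(\Gamma)$ is good.* The Mazur map $M(y)=\operatorname{sgn}(y)|y|^{1/2}$ is a uniformly continuous bijection $\ell_1(\Gamma)\to\ell_2(\Gamma)$ with continuous inverse. If $f:B_{c_0}\to\ell_1(\Gamma)$ is uniformly continuous, then $M\circ f$ converges along $\mathcal W$ by Step 1. Hence so does $f$.

*Step 3: an $\ell_1$-sum of good spaces is good.* Let $f$ be a uniformly continuous map from $B_{c_0}$ into such a sum, and let $\varepsilon>0$. By Step 2, $|f|:B_{c_0}\to\ell_1$ converges in norm along $\mathcal W$. By (1), there is an $N$ with $\|(I-P_N)f(x)\|<\varepsilon$ for $\mathcal W$-most $x$.

Each summand is good, so $P_Nf$ converges in norm along $\mathcal W$. Therefore $f$ maps some member of $\mathcal W$ to a set of diameter at most $3\varepsilon$. Since $\varepsilon$ is arbitrary and the sum is complete, $f$ converges along $\mathcal W$. ∎

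*Proof of Theorem A.* The space and the bijection below are Kalton's construction [K4].

Choose a bounded operator $Q:\ell_1(\Gamma)\to X$ with $B_X\subset Q(B_{\ell_1(\Gamma)})$, taking $\Gamma$ countable if $X$ is separable. Let $Y_n$ be $\ell_1(\Gamma)$ with the equivalent norm
$$\|y\|_n=\max\{2^{-n}\|y\|_{\ell_1(\Gamma)},\|Qy\|\},$$
and put $Z_X=(\sum Y_n)_{\ell_1}$. Proposition 2 gives assertion 2.

For each $x\in X$, choose $h(x)$ with $Qh(x)=x$ and $\|h(x)\|_{\ell_1(\Gamma)}\le\|x\|$. For $x,y\in2^{n+1}B_X$,
$$\|x-y\|\le\|h(x)-h(y)\|_n\le\max\{4,\|x-y\|\}.$$
Lemma 1, applied to the restrictions of $h$, gives $\sigma:X\to Z_X$ with $\omega_\sigma(t)\le33t+4$.

The operator $\widetilde Q:Z_X\to X$ defined by $\widetilde Q(y)=\sum_nQy_n$ is a contraction, and $\widetilde Q\sigma(x)=x$. Put $K=\ker\widetilde Q$. The maps
$$(x,w)\mapsto\sigma(x)+w,\qquad z\mapsto\big(\widetilde Qz,\ z-\sigma(\widetilde Qz)\big)$$
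are mutually inverse bijections between $X\oplus K$ and $Z_X$. Both satisfy $\omega(t)\le Ct+C$ for some $C$. This proves assertion 1. ∎

**Remarks.**

1. Let $M$ be a uniformly discrete metric space. Its Lipschitz-free space $\mathcal F(M)$ embeds isomorphically into an $\ell_1$-sum of free spaces over balls of $M$, each isomorphic to some $\ell_1(\Gamma)$ [K1, Section 4]. By Proposition 2, $c_0$ does not embed uniformly into $\mathcal F(M)$. When $M$ is the integer grid of $c_0$, the space $\mathcal F(M)$ contains $c_0$ coarsely, and Sarı [Sa] showed that it is isomorphic to a separable dual.

2. Cheng and Liu [CL] constructed a separable space $X$ of finite cotype into which $c_0$ embeds uniformly. The space $Z_X$ is isometric to a subspace of $\ell_1(\ell_1\oplus_\infty X)$, so it has finite cotype too. Their theorem and Theorem A thus give a counterexample in which both spaces have finite cotype.

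## 4. An obstruction for Tsirelson sums

Let $T^*$ be Tsirelson's original space and $T$ its dual. Both are reflexive, with normalized $1$-unconditional bases that are dual to each other. We need two further facts.

- **(T1)** If $w_1,\dots,w_k\in T^*$ are supported on successive intervals of $(k,\infty)$, then $\|\sum_jw_j\|\le2\max_j\|w_j\|$. See [BLS, (2.13)].
- **(T2)** The basis $(e_n)$ of $T^*$ is equivalent to $(e_{2n-1})$ and to $(e_{2n})$. See [CS, Chapter I] and dualize.

Property (T1) passes to every $T^*$-sum.

For $f:S_1\times\dots\times S_k\to Y$, let $\Delta(f)$ be the supremum of $\|f(s)-f(t)\|$ over pairs $s,t$ that differ in at most one coordinate. If $\Delta(f)<\infty$, then $f$ is bounded.

We say that $Y$ has **property (HC)** with constant $C$ if $Y$ is reflexive and
$$\lim_{\mathcal V}\big\|f-w\text{-}\lim_{\mathcal V}f\big\|\le C\Delta(f)$$
for every $k$, every such $f$ with $\Delta(f)<\infty$, and every product $\mathcal V=\mathcal V_1\otimes\dots\otimes\mathcal V_k$ of ultrafilters on the sets $S_i$. This property is preserved by isomorphisms and finite direct sums, with a change of constant.

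The next lemma is an ultrafilter version of the Hamming concentration inequality of [BLS].

**Lemma 3.** *If the spaces $F_m$ are finite-dimensional, then $(\sum F_m)_{T^*}$ has (HC) with constant $2$. In particular, $T^*$ does.*

*Proof.* Put $f_k=f$, and let $f_{j-1}(s_1,\dots,s_{j-1})$ be the weak limit of $f_j(s_1,\dots,s_j)$ along $\mathcal V_j$. Then $f_0$ is the weak limit of $f$ along $\mathcal V$.

Put $d_j=f_j-f_{j-1}$. Weak lower semicontinuity of the norm gives $\Delta(f_j)\le\Delta(f)$, and then $\|d_j\|\le\Delta(f)$. For fixed $s_1,\dots,s_{j-1}$, the map $d_j$ is weakly null along $\mathcal V_j$.

Fix $\eta>0$ and put $N_0=k$. Recursively choose integers $N_j=N_j(s_1,\dots,s_j)>N_{j-1}$ with
$$\|(I-P_{N_j})d_j(s_1,\dots,s_j)\|<\eta.$$
The projection $P_{N_{j-1}}$ has finite rank and depends only on $s_1,\dots,s_{j-1}$. Hence, for $\mathcal V$-most $s$, we have $\|P_{N_{j-1}}d_j\|<\eta$ for all $j$.

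For such $s$, each $d_j$ is within $2\eta$ of the block $(P_{N_j}-P_{N_{j-1}})d_j$, which has norm at most $\Delta(f)$. By (T1),
$$\|f(s)-f_0\|=\Big\|\sum_jd_j\Big\|\le2\Delta(f)+2k\eta.$$
Let $\eta\to0$. ∎

**Proposition 4.** *Let $Y=(\sum Y_n)_{T^*}$, where each $Y_n$ has (HC), with a constant that may depend on $n$. Let $X$ be an infinite-dimensional Banach space of finite cotype. Then $\rho_f(1/2)=0$ for every uniformly continuous $f:B_X\to Y$.*

*Proof.* By finite cotype, there are positive numbers $\delta_k\to0$ with the following property. For any unit vectors $z_1,\dots,z_k\in X$, there are signs $\theta_j$ with $\delta_k\|\sum_j\theta_jz_j\|\ge1$.

Let $(v_n)$ be a normalized basic sequence in $X$ with basis constant at most $2$. Let $r(x)=x/\max\{1,\|x\|\}$. This retraction onto $B_X$ is $2$-Lipschitz.

*Step 1: a configuration with two scales.* For each $m$ there are only finitely many sign vectors of length $m$. So we can choose $\theta^m\in\{\pm1\}^m$ such that
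$$z_m(\mathbf n)=r\Big(\delta_m\sum_{i=1}^m\theta_i^mv_{n_i}\Big),\qquad\mathbf n\in\mathbb N^m,$$
has norm one for $\mathcal U_m$-most $\mathbf n$. Note that $\Delta(z_m)\le4\delta_m$.

Fix $\varepsilon>0$, and fix $k$ with $\delta_k\le1$ and $\omega_f(4\delta_k)<\varepsilon$. For $\mathbf m\in\mathbb N^k$, consider the ultrafilter
$$\mathcal V_{\mathbf m}=\mathcal U_{m_1}\otimes\dots\otimes\mathcal U_{m_k}=\mathcal U_{m_1+\dots+m_k}\quad\text{on}\quad\mathbb N^{m_1}\times\dots\times\mathbb N^{m_k}.$$
For each $\mathbf m$, some $\theta\in\{\pm1\}^k$ satisfies $\delta_k\|\sum_j\theta_jz_{m_j}(s_j)\|\ge1$ for $\mathcal V_{\mathbf m}$-most $s=(s_1,\dots,s_k)$. A single $\theta$ works for $\mathcal U_k$-most $\mathbf m$. Fix it, and define, for every $\mathbf m$,
$$x_{\mathbf m}(s)=r\Big(\delta_k\sum_{j=1}^k\theta_jz_{m_j}(s_j)\Big).$$
Then, for $\mathcal U_k$-most $\mathbf m$,
$$\|x_{\mathbf m}(s)\|=1\quad\text{for }\mathcal V_{\mathbf m}\text{-most }s.\tag{5}$$

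*Step 2: a cutoff independent of $\mathbf m$.* Put $g=|f|:B_X\to T^*$, so that $\omega_g\le\omega_f$. Replacing one vector $z_{m_j}(s_j)$ by any other element of $B_X$ moves $x_{\mathbf m}(s)$ by at most $4\delta_k$.

Let $u(\mathbf m)$ be the weak limit of $g\circ x_{\mathbf m}$ along $\mathcal V_{\mathbf m}$. Apply Lemma 3 to $g\circ x_{\mathbf m}$, viewed as a function of the $k$ variables $s_1,\dots,s_k$. This gives
$$\lim_{\mathcal V_{\mathbf m}}\|g\circ x_{\mathbf m}-u(\mathbf m)\|<2\varepsilon.\tag{6}$$

Suppose that $\mathbf m$ and $\mathbf m'$ differ only in coordinate $j$. Then $u(\mathbf m)-u(\mathbf m')$ is the iterated weak limit of
$$g\big(x_{\mathbf m}(s_1,\dots,s_j,\dots,s_k)\big)-g\big(x_{\mathbf m'}(s_1,\dots,s_j',\dots,s_k)\big),$$
with the variables ordered as $s_1,\dots,s_j,s_j',s_{j+1},\dots,s_k$. Hence $u:\mathbb N^k\to T^*$ satisfies $\Delta(u)\le\omega_f(4\delta_k)<\varepsilon$. A second application of Lemma 3 gives $u_0\in T^*$ with
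$$\lim_{\mathcal U_k}\|u-u_0\|<2\varepsilon.\tag{7}$$

Choose $N$ with $\|(I-P_N)u_0\|<\varepsilon$. By (1), (6) and (7), for $\mathcal U_k$-most $\mathbf m$,
$$\|(I-P_N)f(x_{\mathbf m}(s))\|<5\varepsilon\quad\text{for }\mathcal V_{\mathbf m}\text{-most }s.\tag{8}$$

*Step 3: the first $N$ coordinates.* The space $P_NY$ has (HC) with some constant $C_N$. Since $\delta_m\to0$, we can fix $\mathbf m$ satisfying (5), (8) and
$$C_N\,\omega_f\big(8\max_j\delta_{m_j}\big)<\varepsilon.$$
Now view $x_{\mathbf m}$ as a function of $m_1+\dots+m_k$ integer variables. Changing one of them moves $x_{\mathbf m}$ by at most $8\max_j\delta_{m_j}$. By (HC), there is $y\in P_NY$ with $\|P_Nf(x_{\mathbf m}(s))-y\|<\varepsilon$ for $\mathcal V_{\mathbf m}$-most $s$.

We have therefore found a set $A\in\mathcal U_{m_1+\dots+m_k}$ on which
$$\|x_{\mathbf m}(s)\|=1\quad\text{and}\quad\|f(x_{\mathbf m}(s))-y\|<6\varepsilon.$$
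By (2), choose $s,t\in A$ such that every entry of $s$ is smaller than every entry of $t$. A basis projection of $(v_n)$ maps $x_{\mathbf m}(s)-x_{\mathbf m}(t)$ to $x_{\mathbf m}(s)$. Hence $\|x_{\mathbf m}(s)-x_{\mathbf m}(t)\|\ge1/2$, and so $\rho_f(1/2)\le12\varepsilon$. Since $\varepsilon$ was arbitrary, $\rho_f(1/2)=0$. ∎

## 5. Proof of Theorem B

By Lemma 3 and Proposition 4, no renorming of a space $(\sum F_m)_{T^*}$, with the $F_m$ finite-dimensional, contains a uniform copy of $B_{\ell_2}$. Nevertheless, such renormings contain $B_{\ell_2}$ with arbitrarily small additive error.

**Proposition 5.** *Let $V$ have nontrivial type and an unconditional finite-dimensional decomposition. Let $p$ be a continuous seminorm on $V$, let $A\subset V$ be bounded, and let $\varepsilon>0$. There are finite-dimensional spaces $F_m$, a space $Y$ isomorphic to $(\sum F_m)_{T^*}$, and a map $h:A\to Y$ such that*
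$$\big|\,\|h(x)-h(y)\|_Y-p(x-y)\,\big|\le\varepsilon\qquad(x,y\in A).$$

We use two classical theorems.

- **Maurey–Pietsch** ([DJT, Theorem 11.14 and Chapter 2]). Let $G$ have cotype $q_0<\infty$, let $q>q_0$, and let $\Omega$ be a compact Hausdorff space. There is a constant $C$ such that every operator $U:C(\Omega)\to G$ admits a probability measure $\mu$ on $\Omega$ with $\|Ut\|\le C\|U\|\,\|t\|_{L_q(\mu)}$ for all $t$.
- **Lozanovskii** [L], applied to $T$. Every nonnegative element of $B_{\ell_1}$ is the coordinatewise product of a nonnegative element of $B_T$ and a nonnegative element of $B_{T^*}$.

*Proof.* By scaling, we may assume that $A=B_V$ and $p\le\|\cdot\|$. Put $\eta=\varepsilon/10$ and
$$B=\{b\in V^*:|b(v)|\le p(v)\text{ for all }v\}\subset B_{V^*}.$$
By Hahn–Banach, the linear map $\iota:V\to\ell_\infty(B)$ given by $\iota(x)(b)=b(x)$ satisfies $\|\iota x\|=p(x)$.

Let $\pi_m$ be the finite-rank coordinate projections of the decomposition. Put $\tau_m(x,b)=|b(\pi_mx)|$.

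*Step 1: control measures.* We claim that there are $C,q<\infty$ and nonnegative sequences $\mu(x),\nu(b)\in B_{\ell_1}$ such that
$$\sum_{m\in S}\tau_m(x,b)\le C\min\Big\{\sum_{m\in S}\mu_m(x),\ \sum_{m\in S}\nu_m(b)\Big\}^{1/q}\tag{9}$$
for all $x\in B_V$, $b\in B$ and $S\subset\mathbb N$. For $V=\ell_2$ this is Cauchy–Schwarz, with $\mu_m=x_m^2$ and $\nu_m=b_m^2$.

In general, for $t\in C(\mathbb N\cup\{\infty\})$ let $D_t=\sum_{m\in\mathbb N}t_m\pi_m$. By unconditionality, the operators $t\mapsto D_tx$ and $t\mapsto D_t^*b$ are bounded uniformly in $x\in B_V$ and $b\in B$. Both $V$ and $V^*$ have finite cotype, because $V$ has nontrivial type.

Apply the Maurey–Pietsch theorem to these operators with a common $q$. Let $\mu(x)$ and $\nu(b)$ be the restrictions to $\mathbb N$ of the resulting measures.

For finite $S$, take $t_m=\operatorname{sgn}b(\pi_mx)$ on $S$ and $t=0$ elsewhere. Then
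$$\sum_{m\in S}\tau_m(x,b)=b(D_tx)\le\min\{\|D_tx\|,\|D_t^*b\|\},$$
which gives (9). The case of infinite $S$ follows by taking limits.

*Step 2: factorization.* Factor $\mu(x)$ and $\nu(b)$ by Lozanovskii's theorem, and add the sequence $(2^{-m})$ to one factor of each. We obtain nonnegative sequences with
$$\mu_m(x)\le\alpha_m(x)\alpha'_m(x),\qquad\|\alpha(x)\|_{T^*}\le2,\qquad\|\alpha'(x)\|_T\le1,$$
$$\nu_m(b)\le\beta_m(b)\beta'_m(b),\qquad\|\beta(b)\|_T\le2,\qquad\|\beta'(b)\|_{T^*}\le1,$$
and $\alpha_m(x),\beta_m(b)\ge2^{-m}$.

Fix $x$ and $b$ and omit them from the notation. By duality, $\sum_m\alpha_m\beta_m\le4$ and $\sum_m\alpha'_m\beta'_m\le1$.

For $L>0$, let $S=\{m:\tau_m>L\alpha_m\beta_m\}$. By (9), $\sum_m\tau_m\le C$, so $\sum_{m\in S}\alpha_m\beta_m\le C/L$. Cauchy–Schwarz gives
$$\sum_{m\in S}\min\{\mu_m,\nu_m\}\le\sum_{m\in S}(\alpha_m\beta_m)^{1/2}(\alpha'_m\beta'_m)^{1/2}\le(C/L)^{1/2}.$$
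Apply (9) separately to $S\cap\{\mu_m\le\nu_m\}$ and to $S\cap\{\mu_m>\nu_m\}$. This yields $\sum_{m\in S}\tau_m\le2C(C/L)^{1/(2q)}$. We can therefore fix $L$, independently of $x$ and $b$, such that
$$\sum_{m\in S}\tau_m\le\eta.\tag{10}$$

*Step 3: an operator and an approximate lifting.* Let $\chi(t)=\max\{-L,\min\{t,L\}\}$. For $x\in B_V$, define $H_m(x)\in\ell_\infty(B)$ by
$$H_m(x)(b)=\chi\left(\frac{b(\pi_mx)}{\alpha_m(x)\beta_m(b)}\right).$$
For fixed $m$, the set $\{H_m(x):x\in B_V\}$ is totally bounded. Indeed, the vectors $\pi_mx/\alpha_m(x)$ form a bounded subset of the finite-dimensional space $\pi_mV$. Moreover, $v\mapsto\big(\chi(b(v)/\beta_m(b))\big)_{b\in B}$ is a $2^m$-Lipschitz map into $\ell_\infty(B)$.

Choose a finite $\eta$-net inside this set, and let $F_m\subset\ell_\infty(B)$ be its linear span. For each $x$, choose $G_m(x)$ in the net with $\|G_m(x)-H_m(x)\|\le\eta$. Then $\|G_m(x)\|\le L$.

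Put $W=(\sum F_m)_{T^*}$, and define $h:B_V\to W$ and $Q:W\to\ell_\infty(B)$ by
$$h(x)=\big(\alpha_m(x)G_m(x)\big)_m,\qquad(Qw)(b)=\sum_m\beta_m(b)\,w_m(b).$$
Then $\|h(x)\|_W\le2L$, and $Q$ is linear with $\|Q\|\le2$.

The number $\alpha_m\beta_mH_m(x)(b)$ equals $b(\pi_mx)$ when $m\notin S$. When $m\in S$, the two differ by at most $\tau_m$. By (10),
$$|(Qh(x))(b)-b(x)|\le\eta\sum_m\alpha_m\beta_m+\sum_{m\in S}\tau_m\le5\eta.$$
Thus $\|Qh(x)-\iota x\|\le5\eta$ for all $x\in B_V$.

*Step 4: renorming.* Let $Y$ be $W$ with the equivalent norm
$$\|w\|_Y=\max\Big\{\frac\eta L\|w\|_W,\ \|Qw\|\Big\}.$$
For $w=h(x)-h(y)$, the first term is at most $4\eta$, and the second is within $10\eta$ of $p(x-y)$. So $\|w\|_Y$ is within $10\eta=\varepsilon$ of $p(x-y)$. ∎

*Proof of Theorem B.* Let $D$ be a ball of $X$. We first find $V$ and $p$ as in Proposition 5, and a bounded map $\Phi:D\to V$, such that
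$$p(\Phi(x)-\Phi(y))=\|x-y\|\qquad(x,y\in D).$$

Suppose that $X=V_1/V_0$, where $V_0\subset V_1\subset V$ and $V$ has nontrivial type and an unconditional finite-dimensional decomposition. Take $p(v)=\operatorname{dist}(v,V_0)$, and let $\Phi$ be any bounded choice of representatives.

Suppose instead that $X\subset L_1[0,1]$. Let $H=L_2([0,1]\times\mathbb R)$ and put
$$J(x)(s,t)=\mathbf 1_{\{t<x(s)\}}-\mathbf 1_{\{t<0\}}.$$
Then $J(0)=0$ and $\|J(x)-J(y)\|_H^2=\|x-y\|$. Take the separable Hilbert space $V=\mathbb R\oplus_2H$, and set
$$\Phi(x)=(\|x\|,J(x)),\qquad p(a,\xi)=\sup_{z\in D}|a-2\langle\xi,J(z)\rangle|.$$
Since $\|x\|-2\langle J(x),J(z)\rangle=\|x-z\|-\|z\|$, we get
$$p(\Phi(x)-\Phi(y))=\sup_{z\in D}\big|\|x-z\|-\|y-z\|\big|=\|x-y\|.$$

In either case, take $D=2^{n+1}B_X$ and apply Proposition 5 to $A=\Phi(D)$. By Lemma 3, we obtain a separable space $Y'_n$ with (HC) and a map $h_n:2^{n+1}B_X\to Y'_n$ satisfying (3). After a translation, $h_n(0)=0$. Put
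$$Y_n=Y'_1\oplus_\infty\dots\oplus_\infty Y'_n,\qquad R=\Big(\sum Y_n\Big)_{T^*}.$$
The space $R$ is separable and reflexive. Each $Y_n$ has (HC), so Proposition 4 gives assertion 2.

We have $Y_n\subset Y_{n+1}$ isometrically. By (T2) and unconditionality,
$$(y,y')\mapsto(y_1,y'_1,y_2,y'_2,\dots)$$
is an isomorphic embedding of $R\oplus R$ into $R$. This is assertion 3.

Finally, Lemma 1 gives a coarse Lipschitz embedding of $X$ into $\mathbb R\oplus R$. We may assume that $X\ne0$, in which case $R\ne0$. Then $\mathbb R\oplus R$ embeds isomorphically into $R\oplus R$, and hence into $R$. This proves assertion 1. ∎

## 6. Superreflexive targets

The following observation shows that the space $R$ of Theorem B cannot be superreflexive when $X$ is infinite-dimensional. It combines the classical Chebyshev centre method (see [BL, Chapter 1]) with Rosendal's work [R1, R2]. We include it to show sharpness and make no claim of novelty for it.

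**Proposition 6.** *Let $Y$ be superreflexive, and suppose that $Y\oplus Y$ embeds isomorphically into $Y$. Then a Banach space $X$ embeds coarsely into $Y$ if and only if it embeds uniformly into $Y$.*

*Proof.* Uniform embeddability implies coarse embeddability by the theorem of [R2] quoted in the introduction.

Conversely, let $f:X\to Y$ be a coarse embedding. By Enflo's renorming theorem, we may assume that $Y$ is uniformly convex, with modulus $\delta_Y$. After scaling, $\|f(x)-f(z)\|\le\|x-z\|+1$ for all $x,z$.

*Step 1: a uniformly continuous coarse embedding.* Put
$$\Psi_x(y)=\sup_{z\in X}\big(\|y-f(z)\|-2\|x-z\|\big).$$
This is a continuous convex function of $y$, and
$$\|y-f(x)\|\le\Psi_x(y)\le\|y-f(x)\|+1,\qquad|\Psi_x-\Psi_{x'}|\le2\|x-x'\|.$$
By reflexivity, $\Psi_x$ attains its minimum $m(x)\in[0,1]$ at some point $F(x)$. Since $\|F(x)-f(x)\|\le1$, the map $F$ is a coarse embedding.

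Suppose that $t=\|x-x'\|\le\frac14$, and that $y=F(x)$ and $y'=F(x')$ satisfy $\|y-y'\|\ge\varepsilon>0$. Both $\Psi_x(y)$ and $\Psi_x(y')$ are at most $m(x)+4t\le2$. Put $w=(y+y')/2$, so that $\|w-f(x)\|\le2$.

If $\|x-z\|\ge4$, then $\|w-f(z)\|-2\|x-z\|\le-1$.

If $\|x-z\|<4$, then $y$ and $y'$ lie in the ball about $f(z)$ of radius $a=m(x)+4t+2\|x-z\|$, and $\varepsilon/2\le a\le10$. Uniform convexity gives $\|w-f(z)\|\le a-\frac\varepsilon2\delta_Y(\varepsilon/10)$.

Together these estimates give
$$0\le m(x)\le\Psi_x(w)\le\max\big\{-1,\ m(x)+4t-\tfrac\varepsilon2\delta_Y(\varepsilon/10)\big\}.$$
Hence $t\ge\frac\varepsilon8\delta_Y(\varepsilon/10)$. So $F$ is uniformly continuous.

*Step 2: a uniform embedding.* Translate so that $F(0)=0$. By hypothesis, there are operators $U_0,U_1$ on $Y$ with
$$\|U_0y+U_1y'\|\ge\max\{\|y\|,\|y'\|\}.\tag{11}$$
Let $M\ge1$ bound their norms, put $\gamma_n=(2M)^{-n}/n$, and define
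$$G(x)=\sum_{n\ge1}\gamma_nU_1^{n-1}U_0F(nx).$$
Since $\omega_F(nt)\le n\omega_F(t)$, the series converges absolutely and $\omega_G\le\omega_F$. Applying (11) $n$ times gives
$$\|G(x)-G(x')\|\ge\gamma_n\|F(nx)-F(nx')\|.$$
Thus, for every $t>0$ and all large $n$, we have $\rho_G(t)\ge\gamma_n\rho_F(nt)>0$. So $G$ is a uniform embedding. ∎
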